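\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{remark}{section}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\k}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\mathcal{L}}
\newcommand{\Fr}{\mathcal{A}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Sa}{\mathcal{S}}
\newcommand{\FK}{\mathcal{F}_K}
\newcommand{\Cca}{C_{\operatorname{ca}}}
\newcommand{\mx}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\support}{supp}
\DeclareMathOperator{\range}{range}

\title[Quasi-periodic localization by subscale correction]{Anderson localization for quasi-periodic Schr\"odinger operators on $\R^d$ by subscale correction}
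\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Anderson localization for the continuum operator $-\Delta+\k^2F(\theta+Ax)$ on $\R^d$ in every dimension $d$; $F$ being an analytic function on a torus of any dimension $m>d$. If the minima of $F$ are nondegenerate and $\k$ is large, then, for most frequency matrices $A$ and almost all phases $\theta$, the bottom of the spectrum is pure point with exponentially decaying eigenfunctions. For typical $F$, localization extends to all energies that stay below the classical percolation threshold. The proof eliminates the fine scales exactly by the subscale correction known from the numerical homogenization of Helmholtz problems. This represents a cluster of resonances by a holomorphic matrix whose size is proportional to the volume of the cluster, and makes Bourgain's multiscale analysis available in the continuum.
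\end{abstract}

\maketitle

\section{Introduction}
A superposition of incommensurate periodic potentials is expected to trap slow quantum particles and to let fast ones pass. The model for this effect is the Schr\"odinger operator
\begin{equation}\label{e:model}
 \Op_{A,\theta}=-\Delta+\k^2F(\theta+Ax)\quad\text{in }L^2(\R^d),
\end{equation}
where $F$ is a real analytic function on $\T^m=\R^m/\Z^m$, $m>d$, and $A$ is an $m\times d$ matrix of frequencies. In two dimensions, the trapping has been observed in photonic moir\'e lattices \cite{Wang20} and in optical quasicrystals \cite{Sbr20}. Its mathematical expression is Anderson localization, that is, pure point spectrum with exponentially decaying eigenfunctions.

The case $d=1$ is well developed. Fr\"ohlich, Spencer and Wittwer \cite{FSW90} proved localization at low energies for a sum of two cosines. Positivity of the Lyapunov exponent is studied in \cite{SS91,Bje06}, and Binder, Kinzebulatov and Voda \cite{BKV17} deduce localization from it for analytic $F$ and almost all frequencies. On the lattice $\Z^d$, localization at large coupling is known in higher dimensions as well. After the work \cite{CD93} on cosine-like potentials, the decisive steps for analytic potentials were taken by Bourgain, Goldstein and Schlag \cite{BGS02} for $d=2$ and by Bourgain \cite{Bou07} for all $d$; see \cite{JLS20} for arbitrary numbers of frequencies and \cite{CSZ26} for recent progress on fixed Diophantine frequencies.

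For the operator \eqref{e:model} with $d\geq2$, the known results concern the opposite regime. For trigonometric polynomials and typical frequencies, the absolutely continuous spectrum contains a half-line \cite{KS19,KPS20}, and eigenvalues are excluded at weak coupling in \cite{Shi21}. Apart from sums of one-dimensional operators, localization for \eqref{e:model} has, to our knowledge, remained open. The lattice proofs rest on determinants. They need to represent a cluster of resonant sites, with exponential accuracy, by a matrix whose size depends on the cluster and not on the much larger box around it. In the continuum, cutting out a cluster is a perturbation of infinite rank as soon as $d\geq2$.

A related difficulty arises in the numerical treatment of the Helmholtz equation with large wave number $\k$. Building on \cite{MP14}, Peterseim \cite{Pet17} observed that the indefinite Helmholtz form is coercive on the kernel of a quasi-interpolation operator whenever the mesh width satisfies $H\k\lesssim1$. The fine scales can then be eliminated by coercive problems. What remains is a coarse system with a bounded number of unknowns per wave length and coordinate direction, and this system inherits the stability of the continuous problem. The point that matters here is that the condition on $H$ does not involve the stability constant, which in our setting is exponentially large.

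This paper uses that observation to prove localization for \eqref{e:model} for all $m>d\geq1$. For every analytic $F$ with nondegenerate minima, large $\k$, most $A$ and almost all $\theta$, we obtain localization at the energies below
\begin{equation*}
 \k^2\min F+\k^{1+1/(40d)},
\end{equation*}
whereas the spectrum starts within $\mathcal O(\k)$ of $\k^2\min F$. This covers, for instance, the sum of $m$ plane cosine waves. For typical $F$, we reach all energies below $\k^2(e_*-\delta)$, where $\delta>0$ is arbitrary and $e_*$ is the level at which the classically allowed region begins to percolate.

The architecture of the multiscale analysis (semi-algebraic sets, exclusion of lacunary chains of resonances, Cartan's estimate inside a resonance-free annulus) is Bourgain's \cite{Bou07} and goes back to \cite{BG00,BGS02}. We give full proofs of the versions that we need. The additional ingredients are the exact coarse model with an absorbing term of finite rank on the resonant cluster, the polynomial description of resonances for a differential operator, and the estimates on the initial scale. As in \cite{Bou07}, a set of frequencies of small positive measure is discarded, so that no prescribed matrix $A$ is covered. Whether the range up to $e_*$ can be reached for a prescribed function $F$ is also left open.

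Section~\ref{s:model} states the results. Section~\ref{s:coarse} introduces the coarse model and Section~\ref{s:stab} derives stability estimates from local information. Section~\ref{s:sa} provides the semi-algebraic tools for the multiscale analysis of Section~\ref{s:msa}. Section~\ref{s:init} treats the initial scale and completes the proofs.

\section{Model problem and main results}\label{s:model}
Let $m>d\geq1$ and $\Fr:=[0,1]^{m\times d}$. We write $|\cdot|$ for the maximum norm of vectors and for the Lebesgue measure of sets, $|\cdot|_2$ for the Euclidean norm, and $\|\cdot\|_D$ for the norm of $L^2(D)$. For integers $r\geq0$, sites $n\in\Z^d$ and functions $u\in L^2_{\rm loc}(\R^d)$, set
\begin{equation*}
 Q_r:=[-r-\tfrac12,r+\tfrac12]^d,\qquad [u]_n:=\|u\|_{n+Q_0},\qquad \mx{u}{r}:=\max_{|n|\leq r}[u]_n .
\end{equation*}
We say that $\Op_{A,\theta}$ is \emph{localized below} $\lambda$ if its spectrum in $(-\infty,\lambda]$ is pure point and every corresponding eigenfunction satisfies $[u]_n\leq C_ue^{-|n|/3}$.

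\begin{theorem}[localization at the bottom of the spectrum]\label{t:bottom}
Let $F:\T^m\to\R$ be analytic with positive definite Hessian at each global minimizer, and let $\eta>0$. For every sufficiently large $\k$, there is a set of frequencies $A\in\Fr$ of measure at least $1-\eta$ for which $\Op_{A,\theta}$ is localized below $\k^2\min F+\k^{1+1/(40d)}$ for almost every $\theta\in\T^m$.
\end{theorem}

The second result involves the percolation threshold $e_*(F,A):=\sup_{r\in\mathbb N}e_r(F,A)$, where
\begin{equation*}
 e_r(F,A):=\inf_{\theta\in\T^m}\ \inf_{\Gamma}\ \max_{x\in\Gamma}F(\theta+Ax)
\end{equation*}
and $\Gamma$ runs through the paths in $[-r,r]^d$ from the origin to the boundary. The numbers $e_r$ are nondecreasing in $r$ and continuous in $(F,A)$. For every $\theta$, the components of $\{x\;\vert\;F(\theta+Ax)<e_r\}$ have diameter at most $r$ in the maximum norm. Hence, a classical particle with energy below $e_*$ is trapped. Typical analytic functions are modeled by
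\begin{equation}\label{e:gauss}
 F(y)=F_0(y)+\eps_0\sum_{j\in\Z^m}e^{-|j|}\bigl(\xi_j\cos(2\pi j\cdot y)+\xi_j'\sin(2\pi j\cdot y)\bigr)
\end{equation}
with independent standard normal variables $\xi_j,\xi_j'$.

\begin{theorem}[localization below the percolation threshold]\label{t:perc}
Let $F_0:\T^m\to\R$ be analytic and let $\eps_0,\delta,\eta>0$. For every sufficiently large $\k$, the function \eqref{e:gauss} has the following property with probability at least $1-\eta$. There is a set of frequencies $A\in\Fr$ of measure at least $1-\eta$ for which $\Op_{A,\theta}$ is localized below $\k^2(e_*(F,A)-\delta)$ for almost every $\theta\in\T^m$.
\end{theorem}

\begin{remark}[the energy ranges contain spectrum]
For almost every $A$, the set $\theta+A\R^d$ is dense in $\T^m$. Test functions of width $\k^{-1/2}$ then show that the spectral subspace below $\k^2\min F+C\k$ has infinite dimension. Moreover, \eqref{e:gauss} is almost surely a Morse function by Sard's theorem, and then $e_*(F,A)>\min F$ for almost every $A$; see Section~\ref{ss:bottom}.
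\end{remark}

\begin{remark}[coexistence of spectral types]
If $d\geq2$ and $F$ is a trigonometric polynomial, then for fixed $\k$ and $\theta$ and almost every $A$, the absolutely continuous spectrum of $\Op_{A,\theta}$ contains a half-line \cite{KPS20}. Together with Theorem~\ref{t:bottom}, this shows that, for large $\k$ and most rows $a_1,\dots,a_m$ of $A$, the operator $-\Delta+\k^2\sum_{j=1}^m\cos 2\pi(\theta_j+a_j\cdot x)$ has, for almost all phases, localized states at low energies and extended states at high energies.
\end{remark}

For $K\geq1$, let $\FK$ be the class of real functions on $\T^m$ with a holomorphic extension to $|\Im y|<1/K$ that is bounded by $K$. In Sections~\ref{s:coarse}--\ref{s:msa} we fix $F\in\FK$ and study the Helmholtz-type operator
\begin{equation*}
 P=P(A,E,\theta):=-\Delta+\k^2\bigl(F(\theta+Ax)-E\bigr),\qquad A\in\Fr,\ |E|\leq K.
\end{equation*}
Generic positive constants $C,c$ depend only on $d,m,K$, and $\k$ is assumed to be large in terms of these parameters.

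\section{Quasi-interpolation and the exact coarse model}\label{s:coarse}
This section eliminates the fine scales in a cube and draws a consequence for the set of resonant phases.

\subsection{Cut-off functions}
Let $u\in H^2_{\rm loc}(\R^d)$. If $D'$ contains the $\frac14$-neighborhood of $D$, Caccioppoli's inequality reads $\|\nabla u\|_D\leq C(\k\|u\|_{D'}+\|Pu\|_{D'})$. In particular, there is a generic constant $\Cca$ such that
\begin{equation}\label{e:cacc}
 \|\nabla u\|_{Q_0}\leq\Cca\bigl(\k\mx{u}{1}+\mx{Pu}{1}\bigr).
\end{equation}
For integers $r\geq1$, fix smooth functions $0\leq\chi_r\leq1$ with uniformly bounded first and second derivatives such that $\chi_r=1$ for $|x|\leq r-\frac14$ and $\chi_r=0$ for $|x|\geq r+\frac14$. The commutator $[P,\chi_r]u$ is supported in the layer $\Sigma_r:=Q_r\setminus Q_{r-1}$, and
\begin{equation}\label{e:comm}
 \|[P,\chi_r]u\|\leq C\bigl(\k\|u\|_{\Sigma_r}+\|Pu\|_{\Sigma_r}\bigr).
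\end{equation}

\subsection{Meshes and quasi-interpolation}
Let a cube $X$ be divided into congruent cubes of side $H$. Let $V_H(X)$ be the space of piecewise constant functions, extended by zero outside $X$, and let $\Pi_X$ be the $L^2$-orthogonal projection onto $V_H(X)$. On each element $\tau$, Poincar\'e's inequality gives
\begin{equation}\label{e:poinc}
 \|v-\Pi_Xv\|_\tau\leq \pi^{-1}H\|\nabla v\|_\tau .
\end{equation}
By orthogonality, it follows that
\begin{equation}\label{e:coerc}
 \|\nabla v\|_X^2+\sigma\|\Pi_Xv\|^2\geq\sigma\|v\|_X^2\qquad\text{if }0\leq\sigma H^2\leq\pi^2.
\end{equation}
Up to the end of Section~\ref{s:msa}, the cubes $Q_r$ carry the following mesh.

\begin{assumption}[resolution condition]\label{a:res}
The number $1/H$ is the smallest positive integer such that
\begin{equation*}
 H\k\leq\frac{\pi}{2\max\{\Cca,\sqrt K\}}.
\end{equation*}
\end{assumption}
In particular, $\dim V_H(Q_r)\leq C(\k r)^d$ for $r\geq1$.

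\subsection{Subscale correction}
In the next two lemmas, $\tilde P$ is a closed operator in $L^2(D)$ for some $D\supset X$, $\Pi:=\Pi_X$, $\nu:=\dim V_H(X)$ and $\sigma\in\C$. The inverse of an operator that is not boundedly invertible is assigned the norm $\infty$.

\begin{lemma}[exact coarse model]\label{l:coarse}
Suppose that $T:=(\tilde P+\sigma\Pi)^{-1}$ is bounded, and define $S:=1-\sigma\Pi T$ on $V_H(X)$. Then $\tilde P$ is invertible if and only if $S$ is, and
\begin{equation}\label{e:coarse}
 \tilde P^{-1}=T+\sigma TS^{-1}\Pi T,\qquad S^{-1}=1+\sigma\Pi\tilde P^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
The equation $\tilde Pu=f$ holds if and only if $u=Tf+\sigma Tq$ for some $q\in V_H(X)$ with $Sq=\Pi Tf$; in this case $q=\Pi u$. This proves the first formula when $S$ is invertible. When $\tilde P$ is invertible, the identity $\tilde P^{-1}-T=\sigma\tilde P^{-1}\Pi T$ shows that $(1+\sigma\Pi\tilde P^{-1})S=1$.
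\end{proof}

\begin{remark}[relation to numerical homogenization]
The space $TV_H(X)$ consists of all $u$ for which $\tilde Pu$ is orthogonal to the kernel of $\Pi$. It is the ideal trial space of \cite[Section 4]{Pet17} for our quasi-interpolation, and \eqref{e:coerc} is the coercivity on the kernel that underlies that paper. We impose the constraint by a penalty, as in \cite{CEL18}, because this allows us to choose $\sigma$ imaginary.
\end{remark}

The following lemma replaces the matrix-valued Cartan estimate of \cite{BGS02,Bou05}.

\begin{lemma}[measure of resonant phases]\label{l:cartan}
Let $U=\theta_0+[-\rho,\rho]^m\subset\R^m$ and $M\geq1$. Let $\tilde P(\theta)-\tilde P(\theta_0)$ be bounded and holomorphic in the complex polydisc $|\theta-\theta_0|<12\rho$. Suppose that $|\sigma|\leq e^M$, that $\|(\tilde P(\theta)+\sigma\Pi)^{-1}\|\leq e^M$ in this polydisc, and that $\|\tilde P(\theta^*)^{-1}\|\leq e^M$ for one $\theta^*\in U$. Then, for all $s>0$,
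\begin{equation*}
 \bigl|\{\theta\in U\;\vert\;\|\tilde P(\theta)^{-1}\|>e^s\}\bigr|\leq Ce^{-cs/(\nu M)}|U|.
\end{equation*}
\end{lemma}
\begin{proof}
The function $g:=\det S$ is holomorphic. Since $\|S\|\leq e^{3M}$ and $\|S^{-1}\|\leq\|S\|^{\nu-1}/|g|$, the formulas \eqref{e:coarse} yield
\begin{equation*}
 |g|\leq e^{3\nu M},\qquad|g(\theta^*)|\geq e^{-3\nu M},\qquad\|\tilde P^{-1}\|\leq e^{5\nu M}/|g|.
\end{equation*}
We use Cartan's estimate \cite[Chapter I, Theorem 11]{Lev80}: if $h$ is holomorphic on $|\zeta|\leq2eR$ with $h(0)=1$ and $|h|\leq e^{M'}$, and if $0<\eps<1$, then $\log|h|\geq-M'(2+\log\frac{3e}{2\eps})$ on $|\zeta|\leq R$ outside discs whose radii sum to at most $4\eps R$. Apply it to $h(\zeta)=g(\theta^*+\zeta v)/g(\theta^*)$ with $v\in\R^m$, $|v|=1$, $R=2\rho$ and $M'=6\nu M$. On every ray from $\theta^*$, the points of $U$ with $|g|<e^{5\nu M-s}$ form a set of length at most $C\rho e^{-cs/(\nu M)}$. Integration in polar coordinates gives the assertion.
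\end{proof}

\section{Regular phases and stability}\label{s:stab}
Let $A$ and $E$ be given, and let $\ell\geq1$ and $1\leq\gamma\leq2$. We call a phase $\theta$ \emph{$(\ell,\gamma)$-regular} if there is an integer $1\leq r\leq\ell$ such that
\begin{equation}\label{e:reg}
 [u]_0\leq e^{\ell}\mx{Pu}{r}+e^{-\gamma r}\mx{u}{r}\qquad\text{for all }u\in H^2_{\rm loc}(\R^d).
\end{equation}
The remaining phases form an open set $\Bad(\ell,\gamma)=\Bad_{A,E}(\ell,\gamma)\subset\T^m$, which shrinks as $\ell$ grows. For fixed $\theta$, a site $n\in\Z^d$ is called regular if the phase $\theta+An$ is. This means that \eqref{e:reg} holds with the center $n$ in place of $0$.

\begin{lemma}[exponential decay across regular sites]\label{l:decay}
Let $Y\subset\Z^d$ be a finite set of $(\ell,\gamma)$-regular sites, and let $Y^+$ be the set of sites within distance $\ell$ of $Y$. Then, for all $u\in H^2_{\rm loc}(\R^d)$ and $n\in Y$,
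\begin{equation*}
 [u]_n\leq2e^\ell\max_{j\in Y^+}[Pu]_j+\max_{j\in Y^+\setminus Y}e^{-\gamma|n-j|}[u]_j.
\end{equation*}
\end{lemma}
\begin{proof}
Denote the right-hand side by $b_n$, for all $n\in Y^+$. Suppose that $\omega:=\max_{Y^+}([u]_n-b_n)$ is positive. Then it is attained at some $n\in Y$. Let $r$ be the radius in \eqref{e:reg} at this site. Since $e^{-\gamma r}\leq\frac12$, the triangle inequality shows that $e^\ell\max_{Y^+}[Pu]_j+e^{-\gamma r}b_{n'}\leq b_n$ whenever $|n'-n|\leq r$. Hence, \eqref{e:reg} gives $[u]_n\leq b_n+\omega/2$, a contradiction.
\end{proof}

We truncate the problem by an absorbing exterior. For integers $N\geq1$, let
\begin{equation*}
 P_N:=-\Delta+\k^2\bigl(F(\theta+Ax)-E\bigr)1_{Q_N}+\k^2(1-i)1_{\R^d\setminus Q_N}
\end{equation*}
with domain $H^2(\R^d)$. Part (b) of the next lemma shows that a cluster of irregular sites is stabilized by absorption in its coarse degrees of freedom alone.

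\begin{lemma}[stability]\label{l:stab}
Let $A,E,\theta$ be real.
\begin{enumerate}[(a)]
\item If all sites $|n|\leq N$ are $(\ell,\gamma)$-regular, then $\|P_N^{-1}\|\leq C\k^2N^de^{2\ell}$.
\item If $1\leq R\leq N$ is an integer and all sites $R\leq|n|\leq N$ are $(\ell,\gamma)$-regular, then $\|(P_N-i\Pi_{Q_R})^{-1}\|\leq C\k^2N^de^{2\ell}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\Pi:=\Pi_{Q_R}$ in case (b), and $\Pi:=0$, $R:=0$ in case (a). Given $u\in H^2(\R^d)$, let $f:=(P_N-i\Pi)u$ and $\omega:=(\|f\|\|u\|)^{1/2}$. The imaginary part of $(f,u)$ gives
\begin{equation*}
 \k^2\|u\|^2_{\R^d\setminus Q_N}+\|\Pi u\|^2\leq\omega^2,\qquad\text{and hence}\qquad\|Pu\|\leq\|f\|+C\k\omega.
\end{equation*}
Choose $n$ such that $[u]_n$ is maximal. If $|n|>N$, then $[u]_n\leq\omega$. If $R\leq|n|\leq N$, then $[u]_n\leq2e^\ell\|Pu\|$ by \eqref{e:reg}. If $|n|<R$, then \eqref{e:poinc}, \eqref{e:cacc} and Assumption~\ref{a:res} imply
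\begin{equation*}
 [u]_n\leq\|\Pi u\|+\pi^{-1}H\|\nabla u\|_{n+Q_0}\leq\omega+\tfrac12[u]_n+\tfrac12\|Pu\|.
\end{equation*}
In all cases,
\begin{equation*}
 \|u\|\leq(2N+1)^{d/2}[u]_n+\omega\leq C\k N^{d/2}e^\ell(\|f\|+\omega),
\end{equation*}
and Young's inequality yields $\|u\|\leq C\k^2N^de^{2\ell}\|f\|$. The adjoint of $P_N-i\Pi$ is its complex conjugate and obeys the same estimate. This proves invertibility.
\end{proof}

\section{Semi-algebraic sets}\label{s:sa}
The lemmas of this section are variants of those in \cite[Chapter 9]{Bou05} and \cite[Section 1]{Bou07}, adapted to a full matrix of frequencies.

A subset of a Euclidean space has \emph{complexity} at most $B\geq2$ if it is a Boolean combination of at most $B$ polynomial inequalities of degree at most $B$. The number of real variables will always be bounded in terms of $d$ and $m$. We use the following standard facts \cite[Chapters 5, 7 and 14]{BPR06}. A set that is defined from sets of complexity at most $B$ by a first-order formula of bounded length has complexity at most $B^C$ and at most $B^C$ connected components. A semi-algebraic set has the same measure as its closure, and a semi-algebraic function is smooth on an open subset of full measure in its domain.

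If $Y$ is a subset of a unit cube with complexity at most $B$, and $Y^{(\rho)}$ is the set of centers of closed cubes of side $2\rho$ contained in $Y$, then
\begin{equation}\label{e:erode}
 |Y\setminus Y^{(\rho)}|\leq B^C\rho.
\end{equation}
Indeed, $Y^{(\rho)}$ arises by shrinking $Y$ in one coordinate direction at a time, and each step removes a length of at most $2\rho$ from each of at most $B^C$ intervals on a line. Finally, $\{y\}\in[0,1)^m$ denotes the fractional part of $y$. For $|n|\leq N$ and $N\geq2$, the graph of $A\mapsto\{An\}$ over $\Fr$ has complexity at most $N^C$.

\begin{lemma}[elimination of parameters]\label{l:param}
Let $Y\subset\R^p\times[0,1]^q$ be bounded with complexity at most $B$, and let all sections $Y_y$, $y\in\R^p$, have measure at most $\eta$. Then the tuples $(x_1,\dots,x_{2^p})$ whose entries lie in a common section form a set of measure at most $B^C\eta$.
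\end{lemma}
\begin{proof}
Let $p=1$. Each set $Y^x:=\{y\;\vert\;x\in Y_y\}$ consists of at most $B^C$ intervals, possibly degenerate. If $Y^{x_1}$ and $Y^{x_2}$ intersect, then the infimum $y$ of the intersection is the left endpoint of a component of one of them, say of $Y^{x_1}$. Moreover, $x_2$ belongs to $Y_y\cup\liminf_{j\to\infty}Y_{y+1/j}$, which has measure at most $2\eta$ by Fatou's lemma. Fubini's theorem proves the claim. For $p>1$, apply this argument to the last parameter while the others are fixed. This gives a family of sets of pairs with $p-1$ parameters, complexity at most $B^C$ and measure at most $B^C\eta$, and we conclude by induction.
\end{proof}

\begin{lemma}[elimination of frequencies]\label{l:freq}
Let $Z\subset\Fr\times[0,1]^m$ have complexity at most $B$ and measure at most $\eta\leq1$, and let $2\leq R\leq N$. The set of $A$ such that $(A,\{An\})\in Z$ for some site $R\leq|n|\leq N$ has measure at most
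\begin{equation*}
 B^C\bigl(R^{-1}+N^C\eta^{1/(m+1)}\bigr).
\end{equation*}
\end{lemma}
\begin{proof}
We may assume that $Z$ is closed and $\rho:=\eta^{1/(m+1)}>0$. The set in question is covered by at most $N^C$ sets $\Gamma=\{A\;\vert\;(A,An-l)\in Z\}$ with $l\in\Z^m$. By \eqref{e:erode}, it suffices to estimate the union of the sets $\Gamma^{(\rho)}$. If $A\in\Gamma^{(\rho)}$, then $x:=An-l\in[0,1]^m$ and $w:=Rn/|n|_2^2\in[-1,1]^d$ satisfy
\begin{equation}\label{e:disc}
 (A+R^{-1}vw^{\top},\,x+v)\in Z\qquad\text{for all }v\in[-\rho,\rho]^m.
\end{equation}
Let $Y$ be the set of all $A$ for which \eqref{e:disc} holds with some $(x,w)\in[0,1]^m\times[-1,1]^d$. These pairs form a compact set; let $(x(A),w(A))$ be its lexicographically smallest element. The graph of this function has complexity at most $B^C$. On a line, each of its components attains any value at no more than $B^C$ isolated points. The one-dimensional area formula therefore gives
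\begin{equation*}
 \int_Y\bigl(|Dx|+|Dw|\bigr)\operatorname{d}\!A\leq B^C.
\end{equation*}
Fix a small constant $c_1=c_1(d,m)$. There is an open set $Y'\subset Y$ with $|Y\setminus Y'|\leq B^C/R$ on which $x,w$ are smooth and $|Dx|+|Dw|<c_1R$. The map
\begin{equation*}
 \Phi(A,v):=(A+R^{-1}vw(A)^\top,\,x(A)+v)
\end{equation*}
sends $Y\times[-\rho,\rho]^m$ into $Z$. On $Y'\times(-\rho,\rho)^m$, its derivative has the form
\begin{equation*}
 \begin{pmatrix}I+\mathcal O(c_1)&\mathcal O(R^{-1})\\ \mathcal O(c_1R)&I\end{pmatrix},
\end{equation*}
so that its determinant equals $\det(I+\mathcal O(c_1))\geq\frac12$. The points of this open set are thus isolated in their fibers, and each fiber contains at most $B^C$ of them. The area formula yields $\frac12|Y'|(2\rho)^m\leq B^C\eta$. Hence, $|Y|\leq B^C(R^{-1}+\rho)$.
\end{proof}

\begin{lemma}[exclusion of lacunary chains]\label{l:chain}
Let $J:=2^{m+1}$, and let $Z\subset\Fr\times([0,1]^m)^J$ have complexity at most $B$ and measure at most $\eta\in(0,1]$. Let $N_0:=B\leq R_1\leq N_1\leq\dots\leq R_J\leq N_J$. The set of $A$ such that
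\begin{equation*}
 (A,\{An_1\},\dots,\{An_J\})\in Z\quad\text{for some sites with }R_j\leq|n_j|\leq N_j
\end{equation*}
has measure at most $\sum_{j=1}^JN_{j-1}^C/R_j+N_J^C\eta^c$.
\end{lemma}
\begin{proof}
Set $Z_J:=Z$, $\eta_J:=\eta$ and $\eta_{j-1}:=\eta_j^{1/(m+1)}$. Let $Z_{j-1}$ be the set of $(A,x_1,\dots,x_{j-1})$ over which the section of $Z_j$ contains a closed cube of side $\eta_{j-1}$. These sets have complexity at most $B^C$, and $|Z_j|\leq\eta_j$ by Fubini's theorem. Over the complement of $Z_{j-1}$, the sections of $Z_j$ have measure at most $B^C\eta_{j-1}$ by \eqref{e:erode}.

Let $A$ be as in the statement and write $z_j(A):=(A,\{An_1\},\dots,\{An_j\})$. Either $A\in Z_0$, or there is some $j\geq1$ such that $(A,\{An_j\})$ belongs to
\begin{equation*}
 \{(A',x)\;\vert\;z_{j-1}(A')\notin Z_{j-1},\ (z_{j-1}(A'),x)\in Z_j\}.
\end{equation*}
For fixed $n_1,\dots,n_{j-1}$, this set has complexity at most $N_{j-1}^C$ and measure at most $B^C\eta_0$. Apply Lemma~\ref{l:freq} to it, and sum over $j$ and the at most $N_{j-1}^C$ choices of $n_1,\dots,n_{j-1}$.
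\end{proof}

\section{Multiscale analysis}\label{s:msa}
Each stage of the induction is described by three numbers $\ell,\Lambda,\gamma$ with
\begin{equation}\label{e:scales}
 \Lambda\geq\k,\qquad\log^2\Lambda\leq\ell\leq\Lambda,\qquad\tfrac32\leq\gamma\leq2.
\end{equation}
We abbreviate $L:=\lceil\ell^2\rceil$ and $\tilde\gamma:=\gamma-9/\ell$. Since $\k$ is large, every fixed power of $\Lambda$ is smaller than $e^\ell$. This will be used without comment.

\subsection{Polynomial description of resonances}
Let $\mathcal P:=\Fr\times[-K,K]\times[0,1]^m$ be the box of parameters $(A,E,\theta)$.

\begin{lemma}[semi-algebraic resonant set]\label{l:sa}
Given \eqref{e:scales}, there is a set $\Sa\subset\mathcal P$ of complexity at most $\Lambda^C$ with the following properties.
\begin{enumerate}[(a)]
\item Every section $\Sa_{A,E}\subset[0,1]^m$ has measure at most $e^{-c\log^2\Lambda}$.
\item If $|\Bad_{A,E}(\ell,\gamma)|\leq e^{-\log^2\Lambda}$ and $\theta\in[0,1]^m\setminus\Sa_{A,E}$, then every phase within distance $e^{-3L}$ of $\theta$ is $(L,\tilde\gamma)$-regular with the radius $r=L$.
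\end{enumerate}
\end{lemma}
\begin{proof}
For $t>0$, consider the property
\begin{equation}\label{e:green}
 \|P_L^{-1}\|\leq e^t\qquad\text{and}\qquad\|1_{Q_0}P_L^{-1}1_{\Sigma_L}\|\leq e^{t-\gamma L}.
\end{equation}

\emph{Step 1: If all sites $|n|\leq L$ are $(\ell,\gamma)$-regular, then \eqref{e:green} holds with $t=6\ell$.} Lemma~\ref{l:stab}(a) gives $\|P_L^{-1}\|\leq e^{3\ell}$. If $f$ is supported in $\Sigma_L$ and $u=P_L^{-1}f$, then $Pu=0$ in $Q_{L-1}$. Lemma~\ref{l:decay} with $Y=\{|n|\leq L-1-\ell\}$ yields $[u]_0\leq e^{3\ell-\gamma(L-1-\ell)}\|f\|$, which suffices.

\emph{Step 2: Property \eqref{e:green} with $t=7\ell$ implies the conclusion of (b).} The identity $\chi_Lu=P_L^{-1}(\chi_LPu+[P,\chi_L]u)$ and \eqref{e:comm} show that
\begin{equation*}
 [u]_0\leq e^{8\ell}\mx{Pu}{L}+e^{8\ell-\gamma L}\mx{u}{L}.
\end{equation*}
A change of the phase by at most $e^{-3L}$ changes $\mx{Pu}{L}$ by at most $C\k^2e^{-3L}\mx{u}{L}$. This at most doubles the last term, and $2e^{8\ell-\gamma L}\leq e^{-\tilde\gamma L}$.

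\emph{Step 3: Polynomial approximation.} In a complex $(c/L)$-neighborhood of $\mathcal P$, the potential of $P_L$ is holomorphic in the parameters and bounded by $3K\k^2$. Let $\sigma:=4K\k^2$ and $\Pi:=\Pi_{Q_L}$, whose rank is $\nu\leq\Lambda^C$. By Assumption~\ref{a:res} and \eqref{e:coerc},
\begin{equation*}
 \Re\bigl((P_L+\sigma\Pi)v,v\bigr)\geq\k^2\|v\|^2.
\end{equation*}
Hence, the operators $T$ and $S$ of Lemma~\ref{l:coarse} are holomorphic in this neighborhood, with $\|T\|\leq\k^{-2}$ and $\|S\|\leq5K$. So are the functions
\begin{equation*}
 \Psi_0:=\det S,\qquad\Psi_1:=\Psi_0T+\sigma T\operatorname{adj}(S)\Pi T,\qquad\Psi_2:=1_{Q_0}\Psi_11_{\Sigma_L},
\end{equation*}
and their norms are at most $e^{C\nu}$. By \eqref{e:coarse}, $P_L^{-1}=\Psi_1/\Psi_0$ wherever $\Psi_0\neq0$.

Set $\eps:=e^{-12\nu\ell}$ and $\eps':=\eps^2e^{-2L}$. Truncation of the tensor Chebyshev series at degree $D$ approximates $\Psi_j$ on $\mathcal P$ with an error of at most $L^Ce^{C\nu-cD/L}$. This is less than $\eps'$ for some $D\leq\Lambda^C$. The coefficients of the truncated series span a real normed space of dimension at most $\Lambda^C$. By John's theorem, its norm is equivalent to a Euclidean one up to the square root of the dimension. Consequently, there are a number $1\leq B\leq\Lambda^C$ and nonnegative functions $s_j$, whose squares are polynomials of degree at most $B$, such that
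\begin{equation}\label{e:john}
 s_j-\eps'\leq\|\Psi_j\|\leq Bs_j+\eps'\qquad\text{on }\mathcal P,\quad j=0,1,2.
\end{equation}
With $\alpha_1:=e^{6\ell}$ and $\alpha_2:=e^{6\ell-\gamma L}$, define
\begin{equation*}
 \mathcal G:=\{s_0\geq\eps/(2B),\ s_1\leq4B\alpha_1s_0,\ s_2\leq4B\alpha_2s_0\}\subset\mathcal P.
\end{equation*}
Suppose that \eqref{e:green} holds with $t=6\ell$. The second formula in \eqref{e:coarse} gives $|\Psi_0|\geq\eps$. Then \eqref{e:john} yields $Bs_0\geq|\Psi_0|/2$ and $s_j\leq2\alpha_j|\Psi_0|$ for $j=1,2$, so that the point lies in $\mathcal G$. Conversely, on $\mathcal G$ we have $\eps'\leq\frac12s_0\min\{1,\alpha_j\}$, because $\eps\leq1/(4B)$. Hence, $|\Psi_0|\geq s_0/2>0$ and $\|\Psi_j\|\leq9B^2\alpha_j|\Psi_0|$, so that \eqref{e:green} holds with $t=7\ell$.

\emph{Step 4: Definition of $\Sa$.} Let $\rho:=\exp(-\frac1{2m}\log^2\Lambda)$. We obtain $\Sa$ from $\mathcal P\setminus\mathcal G$ by deleting all sections over $(A,E)$ that contain a closed cube of side $\rho$. Then (a) follows from \eqref{e:erode}. Under the hypothesis of (b), Steps 1 and 3 show that the section of $\mathcal P\setminus\mathcal G$ has measure at most $(2L+1)^de^{-\log^2\Lambda}<\rho^m$. It has therefore not been deleted, and Steps 3 and 2 prove (b).
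\end{proof}

\subsection{The induction}
The starting point is the following condition on a pair $(A,E)$.

\begin{assumption}[initial scale]\label{a:init}
For $t=\k^{1/10}$ and for $t=\k^{1/2}$, it holds that $|\Bad_{A,E}(t,2)|\leq\exp(-t^{2/3})$.
\end{assumption}

Let $\beta\geq d+4$ be an integer that is large compared with the exponents $C$ arising from Lemmas~\ref{l:param}--\ref{l:chain} and \ref{l:sa} in the two proofs below. These exponents do not depend on $\beta$. With $J=2^{m+1}$ and $b:=\beta^{2J-1}$, define $\ell_0:=\k^{1/10}$, $\Lambda_0:=\lceil\k\rceil$, $\gamma_0:=2$ and
\begin{equation*}
 \ell_{k+1}:=\Lambda_k^{\beta b},\qquad\Lambda_{k+1}:=\ell_{k+1}^{3b},\qquad\gamma_{k+1}:=\gamma_k-10/\ell_k.
\end{equation*}
All these triples satisfy \eqref{e:scales}. Let $\Sa^k$ be the corresponding sets of Lemma~\ref{l:sa}.

\begin{theorem}[regularity on all scales]\label{t:msa}
There is a set $\mathcal N\subset\Fr$ with $|\mathcal N|\leq4/\k$ such that every pair $(A,E)$ with $A\notin\mathcal N$ that satisfies Assumption~\ref{a:init} also satisfies, for all $k\geq0$,
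\begin{equation}\label{e:hyp}
 |\Bad(\ell_k,\gamma_k)|\leq e^{-\log^2\Lambda_k}\qquad\text{and}\qquad|\Bad(\Lambda_k,\gamma_k)|\leq e^{-\ell_k^3}.
\end{equation}
\end{theorem}
\begin{proof}
For $k=0$, this follows from Assumption~\ref{a:init}, since $\Bad(\Lambda_0,2)\subset\Bad(\k^{1/2},2)$ and $\k^{1/3}\geq\ell_0^3$. Fix $k$ and omit this index. Let $R_1$ be either of the numbers $\Lambda^\beta$ and $\ell_{k+1}^3$. We show that, outside a set of frequencies of measure at most $1/\Lambda$ that does not depend on $E$, the bounds \eqref{e:hyp} imply
\begin{equation}\label{e:step}
 |\Bad(R_1^b,\gamma_{k+1})|\leq e^{-R_1}.
\end{equation}
The two choices of $R_1$ then give \eqref{e:hyp} for $k+1$, and $\sum_k2/\Lambda_k\leq4/\k$.

\emph{Step 1: A resonance-free annulus.} Let $Z$ be the set of $(A,x_1,\dots,x_J)$ for which there exist $E$ and $\theta$ with $\{\theta+x_j\}\in\Sa_{A,E}$ for all $j$. Its complexity is at most $\Lambda^C$. Lemma~\ref{l:param}, applied for each $A$ with the $m+1$ parameters $(E,\theta)$, gives $|Z|\leq e^{-c\log^2\Lambda}$. We apply Lemma~\ref{l:chain} with $N_j:=R_j^\beta$ and $R_{j+1}:=N_j^\beta$, so that $N_J=R_1^b$. By the choice of $\beta$, each term $N_{j-1}^C/R_j$ is at most $\Lambda^{-2}$. The same holds for the last term in that lemma, because $N_J$ is a fixed power of $\Lambda$. Thus, outside a set of frequencies of measure $1/\Lambda$, the following holds. For every $E$ and $\theta_0$ there are integers $R\geq R_1$ and $N=R^\beta\leq R_1^b$ such that
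\begin{equation}\label{e:annulus}
 \{\theta_0+An\}\notin\Sa_{A,E}\qquad\text{for all }R\leq|n|\leq N.
\end{equation}

\emph{Step 2: The coarse model of the inner cluster.} Let $A$ be such a frequency and assume \eqref{e:hyp}. Partition $[0,1]^m$ into cubes $U=\theta_0+[-\rho,\rho]^m$ with $e^{-5L}\leq\rho\leq e^{-4L}$. Fix one of them, and take $R$ and $N$ from \eqref{e:annulus}. By Lemma~\ref{l:sa}(b), the sites $R\leq|n|\leq N$ are $(L,\tilde\gamma)$-regular for every $\theta\in U$. Lemma~\ref{l:stab}(b) gives the bound $e^{3L}$ for $(P_N-i\Pi_{Q_R})^{-1}$ at $\theta_0$, and a Neumann series shows that
\begin{equation*}
 \|(P_N(\theta)-i\Pi_{Q_R})^{-1}\|\leq2e^{3L}\qquad\text{for all }\theta\in\C^m\text{ with }|\theta-\theta_0|<12\rho.
\end{equation*}
Since $(2N+1)^de^{-\ell^3}<|U|$, the second bound in \eqref{e:hyp} provides some $\theta^*\in U$ for which all sites $|n|\leq N$ are $(\Lambda,\gamma)$-regular. Then $\|P_N(\theta^*)^{-1}\|\leq e^{3\Lambda}$ by Lemma~\ref{l:stab}(a). We may thus use Lemma~\ref{l:cartan} with $\sigma=-i$, $M\leq C\Lambda^2$ and $\nu\leq C(\k R)^d$. It is essential that $\nu$ is governed by $R$ and not by $N$. For $s:=R^{d+3}$ we have $s/(\nu M)\geq cR^2$. Hence,
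\begin{equation}\label{e:nonres}
 \|P_N(\theta)^{-1}\|\leq e^s
\end{equation}
for all $\theta\in U$ outside a set of measure at most $e^{-R_1}|U|$.

\emph{Step 3: Regularity on the new scale.} Let $\theta\in U$ satisfy \eqref{e:nonres}, let $u\in H^2_{\rm loc}(\R^d)$, and set $j:=R+3s\leq N-L$. Since $P_N(\chi_ju)=P(\chi_ju)$, the estimates \eqref{e:nonres} and \eqref{e:comm} yield
\begin{equation*}
 \mx{u}{R}\leq e^{2s}\Bigl(\mx{Pu}{N}+\max_{|n|=j}[u]_n\Bigr).
\end{equation*}
Lemma~\ref{l:decay} with $Y=\{R\leq|n|\leq N-L\}$ shows that, for $|n|=j$,
\begin{equation*}
 [u]_n\leq2e^L\mx{Pu}{N}+e^{-3s}\mx{u}{R}+e^{-\tilde\gamma(N-L-j)}\mx{u}{N}.
\end{equation*}
We combine both bounds, absorb the term with $\mx{u}{R}$, and use $L,R\leq s$ to obtain
\begin{equation*}
 [u]_0\leq e^{4s}\mx{Pu}{N}+e^{13s-\tilde\gamma N}\mx{u}{N}.
\end{equation*}
As $13s/N\leq13/R\leq1/\ell$, the phase $\theta$ is $(N,\gamma_{k+1})$-regular. Summation over the cubes $U$ proves \eqref{e:step}.
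\end{proof}

\subsection{Decay of generalized eigenfunctions}
It remains to exclude double resonances.

\begin{theorem}[localization criterion]\label{t:crit}
Let $F\in\FK$ and let $\k$ be sufficiently large in terms of $d,m,K$. For all $A\in\Fr$ outside a set of measure at most $4/\k$, the following holds. If $E_*\leq K$ and Assumption~\ref{a:init} is satisfied for all $E\in[-K,E_*]$, then $\Op_{A,\theta}$ is localized below $\k^2E_*$ for almost every $\theta$.
\end{theorem}
\begin{proof}
For $\theta\in[0,1)^m$, let $Z^k_\theta$ be the set of $(A,x)$ such that both $\theta$ and $\{\theta+x\}$ lie in $\Sa^k_{A,E}$ for some $E$. Lemma~\ref{l:param} with the single parameter $E$ gives $\int|Z^k_\theta|\operatorname{d}\!\theta\leq e^{-c\log^2\Lambda_k}$. Apply Lemma~\ref{l:freq} to each $Z^k_\theta$ and integrate with Jensen's inequality. By the choice of $\beta$, the pairs $(A,\theta)$ such that
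\begin{equation}\label{e:double}
 (A,\{An\})\in Z^k_\theta\quad\text{for some site }\Lambda_k^\beta\leq|n|\leq3\Lambda_{k+1}^\beta
\end{equation}
form a set of measure at most $1/\Lambda_k$. By the Borel--Cantelli lemma, for almost every $(A,\theta)$, the event \eqref{e:double} occurs for only finitely many $k$, and the same is true for each translate $(A,\{\theta+An_0\})$, $n_0\in\Z^d$.

Fix such a pair with $A\notin\mathcal N$, and let $E$ satisfy Assumption~\ref{a:init}. Let $u\neq0$ solve $Pu=0$ with $[u]_n$ polynomially bounded. After a translation, $[u]_0>0$. Write $L_k:=\lceil\ell_k^2\rceil$. If $\theta\notin\Sa^k_{A,E}$, then Theorem~\ref{t:msa} and Lemma~\ref{l:sa}(b) give $[u]_0\leq e^{-L_k}\mx{u}{L_k}$, which is false for large $k$. Hence, $\theta\in\Sa^k_{A,E}$ for all large $k$. Since \eqref{e:double} fails, all sites $\Lambda_k^\beta\leq|n|\leq3\Lambda_{k+1}^\beta$ are $(L_k,1)$-regular. For $2\Lambda_k^\beta\leq|n|\leq2\Lambda_{k+1}^\beta$, we apply Lemma~\ref{l:decay} to the sites within distance $|n|/2$ of $n$ and find
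\begin{equation*}
 [u]_n\leq e^{-|n|/2}\mx{u}{2|n|}.
\end{equation*}
Thus, $[u]_n\leq C_ue^{-|n|/3}$ for all $n$.

For a Schr\"odinger operator with bounded potential, almost every energy with respect to the spectral measure admits a nonzero polynomially bounded solution \cite[Section C.5]{Sim82}. The spectrum lies in $[-\k^2K,\infty)$. Below $\k^2E_*$, the spectral measure is therefore carried by eigenvalues, and all corresponding eigenfunctions decay as claimed. Fubini's theorem completes the proof.
\end{proof}

\section{The initial scale}\label{s:init}
This section verifies Assumption~\ref{a:init} in the two settings of Section~\ref{s:model}. Constants may now also depend on the data that are fixed in the respective proof, but not on $\k$, $E$ or $\theta$. Below the percolation threshold, the assumption reduces to a statement on a cube of fixed size.

\begin{lemma}[trapping]\label{l:trap}
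Let $F\in\FK$, $r\in\mathbb N$ and $\delta>0$, and let $\k$ be large in terms of $d,m,K,r,\delta$. Let $E\leq e_r(F,A)-\delta$ and $\k^{1/10}\leq t\leq\k^{1/2}$. If all Dirichlet eigenvalues of $\Op_{A,\theta}$ on $D:=Q_{r+1}$ have distance at least $e^{-t/2}$ from $\k^2E$, then $\theta$ is $(t,2)$-regular.
\end{lemma}
\begin{proof}
Write $V(x):=F(\theta+Ax)$, and let $O\subset Q_r$ be the union of those components of $\{V<e_r\}$ that meet $Q_0$. Choose a smooth function $0\leq\psi\leq1$ that equals $1$ below $e_r-\delta/2$ and $0$ above $e_r-\delta/4$. Then
\begin{equation*}
 \chi:=(1-\psi(V))\chi_1+\psi(V)1_O
\end{equation*}
is smooth, has first and second derivatives bounded by $C$, equals $1$ on $Q_0$ and vanishes outside $Q_r$. It is locally constant where $V<e_r-\delta/2$. Hence, there is a constant $0<\delta'\leq\frac12$ such that $V-E\geq\delta/4$ within Euclidean distance $\delta'$ of $G:=\support\nabla\chi$.

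We use Agmon's argument \cite{Agm82} with $\phi:=(e^{-\alpha\dist(\cdot,G)}-e^{-\alpha\delta'})_+$ and $\alpha:=\k\sqrt\delta/4$. The identity
\begin{equation*}
 \|\nabla(\phi u)\|^2+\int\bigl(\k^2(V-E)\phi^2-|\nabla\phi|_2^2\bigr)|u|^2\operatorname{d}\!x=\Re(Pu,\phi^2u)
\end{equation*}
and the bound $|\nabla\phi|_2\leq\alpha(\phi+e^{-\alpha\delta'})1_D$ give
\begin{equation*}
 \|\nabla(\phi u)\|^2+\tfrac18\k^2\delta\|\phi u\|^2\leq\|Pu\|_D\|\phi u\|+2\alpha^2e^{-2\alpha\delta'}\|u\|_D^2.
\end{equation*}
On $G$, the weight $\phi$ is a constant larger than $\frac12$. It follows that $\|[P,\chi]u\|\leq C\|Pu\|_D+e^{-c\k}\|u\|_D$. By the hypothesis on the eigenvalues,
\begin{equation*}
 [u]_0\leq\|\chi u\|\leq e^{t/2}\|P(\chi u)\|\leq Ce^{t/2}\bigl(\mx{Pu}{r+1}+e^{-c\k}\mx{u}{r+1}\bigr).
\end{equation*}
For large $\k$, this is \eqref{e:reg} with the radius $r+1$.
\end{proof}

\subsection{The bottom of the spectrum}\label{ss:bottom}
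Near a minimum of $F$, the local wave number is much smaller than $\k$. A mesh that resolves only this local wave number leads to a very small coarse model.

\begin{proof}[Proof of Theorem~\ref{t:bottom}]
We may assume that $\min F=0$. Set $E_*:=\k^{-1+1/(40d)}$. The set $\mathcal M$ of minimizers is finite, and $F\geq c\dist(\cdot,\mathcal M)^2$. Since $m>d$, almost every $A$ is injective and has no nonzero vector of the countable set $\mathcal M-\mathcal M+\Z^m$ in its range. For small $c_0>0$, the condition
\begin{equation}\label{e:quad}
 F(z+Ax)\geq c_0|x|^2\qquad\text{for all }z\in\mathcal M\text{ and }|x|\leq5
\end{equation}
therefore defines a compact set of frequencies of measure at least $1-\eta/2$. On this set, $F(\theta)$ and $F(\theta+Ax)$ cannot both vanish if $|x|=1$. By compactness, $e_1(F,A)\geq c$.

Let $A$ satisfy \eqref{e:quad}, let $E\leq E_*$, and let $\tilde P(\theta)$ be the Dirichlet realization of $P$ on $Q_2$. In view of Lemma~\ref{l:trap} and Theorem~\ref{t:crit}, it suffices to prove that
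\begin{equation}\label{e:wegner}
 \bigl|\{\theta\in\T^m\;\vert\;\|\tilde P(\theta)^{-1}\|>e^{t/2}\}\bigr|\leq\exp(-t^{2/3})\qquad\text{for }t\geq\k^{1/10}.
\end{equation}
Call $\theta$ \emph{low} if $F(\theta+Ax_0)<2E_*$ for some $x_0\in Q_2$. For all other phases, $\tilde P(\theta)\geq\k^2E_*\geq1$. The low phases in $[0,1]^m$ lie within distance $C\sqrt{E_*}$ of a bounded number of $d$-dimensional planes. We can thus partition $[0,1]^m$ into cubes $U=\theta_0+[-\rho,\rho]^m$, with $\sqrt{E_*}\leq\rho\leq C\sqrt{E_*}$, each of which contains a phase $\theta^*$ that is not low.

Only cubes that also contain a low phase contribute to \eqref{e:wegner}. Fix such a cube and a corresponding point $x_0$. There is some $z\in\mathcal M$ such that, for all complex $\theta$ with $|\theta-\theta_0|<12\rho$, we have $\theta+Ax=y+\zeta$ modulo $\Z^m$, where $y:=z+A(x-x_0)$ and $|\zeta|\leq C\rho$. Since $F\geq0$, it holds that $|\nabla F|\leq C\sqrt F$. Taylor's formula and \eqref{e:quad} show that, for $x\in Q_2$,
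\begin{equation*}
 \Re F(\theta+Ax)-E\geq\tfrac12F(y)-C\rho^2\geq\tfrac12c_0|x-x_0|^2-C_1\rho^2.
\end{equation*}
The right-hand side is at least $\rho^2$ outside a cube $X\subset Q_2$ of side $C\rho$. Set $\sigma:=(C_1+1)\k^2\rho^2$, and equip $X$ with the coarsest uniform mesh that satisfies $\sigma H^2\leq\pi^2$. Then \eqref{e:coerc} yields
\begin{equation*}
 \Re\bigl((\tilde P(\theta)+\sigma\Pi_X)v,v\bigr)\geq\k^2\rho^2\|v\|^2\geq\|v\|^2
\end{equation*}
throughout the polydisc, and $\nu=\dim V_H(X)\leq C(\k\rho^2)^d\leq C\k^{1/40}$. Lemma~\ref{l:cartan} applies with $M=3\log\k$. After summation over the cubes, it bounds the left-hand side of \eqref{e:wegner} by $C\exp(-ct\k^{-1/40}/\log\k)$. This suffices because $t^{1/3}\geq\k^{1/30}$.
\end{proof}

\subsection{Energies up to the percolation threshold}
At energies of order $\k^2$ above the minimum, a well carries about $\k^d$ coarse degrees of freedom, which is too many for Lemma~\ref{l:cartan} on the initial scale. We instead use the randomness of $F$ to separate the spectra of different wells. The idea of varying $F$ for this purpose is known from Chulaevsky's work on lattice models \cite{Chu12}. Here it is needed on one scale only.

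\begin{proof}[Proof of Theorem~\ref{t:perc}]
Fix $r\in\mathbb N$ and an injective $A$ with $\range A\cap\Z^m=\{0\}$; almost every $A$ has these properties. Let $\mu_1(\theta)\leq\mu_2(\theta)\leq\dots$ be the Dirichlet eigenvalues of $\Op_{A,\theta}$ on $D:=Q_{r+1}$. They depend on $F$ only through its values on $\Gamma_\theta:=\theta+AD\subset\T^m$. Let $\rho>0$ be small, and set $\|g\|_*^2:=\sum_je^{2|j|}|\hat g(j)|^2$ for functions on $\T^m$.

\emph{Step 1: For every $\theta$, and for all $\theta'$ outside a set of measure $C\rho$, there is a real function $g$ with}
\begin{equation}\label{e:sep}
 g\leq\rho/4\text{ on }\Gamma_\theta,\qquad g\geq3\rho/4\text{ on }\Gamma_{\theta'},\qquad\|g\|_*\leq\rho^{-C}.
\end{equation}
By translation, we may take $\theta=0$. For some $0<s_0\leq\frac12$, the map $(x,s)\mapsto Ax+s$ embeds $5D\times\{s\perp\range A,\ |s|_2\leq2s_0\}$ into $\T^m$. Suppose first that $\theta'=Ax'+s'$ with $x'\in3D$, $s'\perp\range A$ and $|s'|_2\leq s_0$. We discard the phases with $|s'|_2<\rho$. For the others, define $g_0(Ax+s):=s\cdot s'/|s'|_2$ on the embedded set and $g_0:=0$ elsewhere. If $\theta'$ is not of this form, then $\Gamma_0$ and $\Gamma_{\theta'}$ have distance at least $4c$, and we let $g_0$ be the indicator function of the $2c$-neighborhood of $\Gamma_{\theta'}$.

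In both cases, $|g_0|\leq1$, $g_0=0$ on $\Gamma_0$, $g_0\geq\rho$ on $\Gamma_{\theta'}$, and $g_0$ is affine on a ball of fixed radius around each point of these two sets. Let $g$ be the convolution of $g_0$ with a centered Gaussian of variance $\tau$. By symmetry of the Gaussian, $|g-g_0|\leq Ce^{-c/\tau}$ on both sets. Moreover,
\begin{equation*}
 \|g\|_*\leq\sup_je^{|j|-2\pi^2\tau|j|^2}\leq e^{C/\tau}.
\end{equation*}
A small multiple $\tau$ of $1/|\log\rho|$ gives \eqref{e:sep}.

\emph{Step 2: Separation of spectra.} The function $g$ is represented by the series in \eqref{e:gauss} with a coefficient sequence of $\ell^2$-norm $\|g\|_*$. Projection of the Gaussian sequence onto this direction shows that $F=F'+\eps_0\xi g/\|g\|_*$, where $\xi$ is standard normal and independent of $F'$. By \eqref{e:sep} and the min-max principle, every difference $\mu_j(\theta')-\mu_i(\theta)$ increases with $\xi$ at a rate of at least $\rho^C$. Hence,
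\begin{equation*}
 \mathbb P\bigl(|\mu_j(\theta')-\mu_i(\theta)|\leq2e^{-t/2}\bigr)\leq Ce^{-t/2}\rho^{-C}.
\end{equation*}
Let $w_t(F,A)$ be the measure of the set of pairs $(\theta,\theta')$ for which this event occurs with some $i,j\leq\k^{d+1}$. For $t\geq\k^{1/10}$, the choice $\rho=e^{-c't}$ with small $c'>0$ gives
\begin{equation}\label{e:pairs}
 \mathbb E\,w_t\leq C\rho+C\k^{2d+2}e^{-t/2}\rho^{-C}\leq e^{-ct}.
\end{equation}

\emph{Step 3: Conclusion.} We may assume that $\eta<1$. Consider the product of the law of $F$ and the Lebesgue measure on $\Fr$. Since $F$ is almost surely analytic, we can fix $K$ and $r$ such that
\begin{equation}\label{e:event1}
 F\in\FK\qquad\text{and}\qquad e_r(F,A)\geq e_*(F,A)-\delta/2
\end{equation}
outside a set of product measure $\eta^2/4$. By \eqref{e:pairs}, Markov's inequality and dominated convergence in $A$, we also have, for large $\k$ and outside a set of product measure $\eta^2/4$,
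\begin{equation}\label{e:event2}
 w_t(F,A)\leq\exp(-2t^{2/3})\qquad\text{for }t=\k^{1/10}\text{ and }t=\k^{1/2}.
\end{equation}
Assume \eqref{e:event1} and \eqref{e:event2}, and let $-K\leq E\leq e_*-\delta$. Let $\Theta$ be the set of phases for which some $\mu_j(\theta)$ has distance less than $e^{-t/2}$ from $\k^2E$. Since $\mu_j\geq cj^{2/d}-K\k^2$, only indices $j\leq\k^{d+1}$ can occur. Every pair in $\Theta\times\Theta$ therefore contributes to $w_t$, and $|\Theta|\leq w_t^{1/2}\leq\exp(-t^{2/3})$. By Lemma~\ref{l:trap}, Assumption~\ref{a:init} holds for all these energies.

By Markov's inequality, with probability at least $1-\eta$, the function $F$ satisfies \eqref{e:event1} and \eqref{e:event2} for all $A$ outside a set of measure $\eta/2$. Theorem~\ref{t:crit} removes a further set of measure at most $4/\k\leq\eta/2$ and yields the assertion.
\end{proof}

\end{document}
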